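# Local Projection without Sparsity: Minimax Rates and Inference for High-Dimensional Impulse Responses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately an impulse response can be learned from $T$ observations of an $N$-dimensional moving average of infinite order, with neither sparsity nor a finite lag order. The spectral density is assumed bounded above and below, with smoothness $\beta>1/2$. We find the minimax rate, up to logarithms, at every horizon $h\le T/2$, for $N\le T^{1-\epsilon}$ and for $N\ge T^{1+\epsilon}$. The boundary for root-$T$ inference is $(T/N)\max(T/N,h)\approx T^{1/(2\beta)}$. Thus the critical dimension at a fixed horizon is $T^{1-1/(4\beta)}$, and longer horizons admit more variables. Past this boundary the rate has infinitely many phase transitions. A local projection with higher-order corrections attains the rate. Inside the boundary it is asymptotically normal and needs no long-run variance estimator.

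## 1 Introduction

The local projection (LP) of Jordà (2005) estimates an impulse response by regressing a future outcome on current and lagged variables. Its credibility rests on controlling for enough variables and enough lags. With $N$ variables and $p$ lags there are $Np$ regressors, so the two demands compete for the same $T$ observations. This paper asks how many variables, and how long a memory, any method can accommodate. Three streams of work bear on the question.

The first keeps $N$ fixed. Lewis and Reinsel (1985) study autoregressions of growing order. Montiel Olea and Plagborg-Møller (2021) show that LP inference is valid over a wide range of persistence and horizons. Xu (2026) allows infinitely many lags and shows that LP can then be efficient. Montiel Olea et al. (2024) explain that its misspecification bias is a product of two errors.

The second lets $N$ grow. Krampe et al. (2023) and Dettaa and Wang (2024) assume a sparse vector autoregression (VAR), while Adamek et al. (2024) and Cha (2024) assume approximately sparse projections. Yu et al. (2026) allow general learners that converge fast enough. Our starting point is Gao, Liu and Peng (2026), who pose the long-horizon problem for a high-dimensional MA($\infty$) process. They obtain inference when the projection has finitely many lags and sparse coefficients, and they ask in an appendix how far one can go without such structure. The question matters because sparsity is doubtful in economic data (Giannone et al., 2021) and is not preserved across horizons (Dettaa and Wang, 2024). With many dense controls, least squares can be inconsistent (Mikusheva and Sølvsten, 2023).

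The third estimates nonlinear functionals from independent data. We borrow from it:

- random-bump lower bounds (Bickel and Ritov, 1988);
- higher-order corrections with hyperbolic truncation (Robins et al., 2008);
- unbiased estimation of products of covariances (Kong and Valiant, 2018).

See also Koltchinskii and Zhilova (2021) on smooth functionals of a large covariance matrix, and Aronow and Lopatto (2026) on the effect of an unknown design. These results do not cover a single dependent trajectory.

Our contributions are as follows.

1. We find the minimax rate jointly in $(N,T,h)$ for the dense MA($\infty$) model, up to logarithms. To our knowledge, this is the first such result.
2. We construct normal confidence intervals throughout the root-$T$ region, apart from a logarithmic margin. If $\sum_\ell\ell\|B_\ell\|$ is bounded, they allow nearly $T^{3/4}$ variables at every horizon, and more at long horizons.
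3. We show that the regression constraint $Np\le T$ is not fundamental. For every $N\le T^{1-\epsilon}$, the error is at most $T^{-\beta/(2\beta+1)}$ up to logarithms, which is the classical rate for a *scalar* spectral density. For $N\ge T^{1+\epsilon}$, no estimator has a better rate than the estimate zero.
4. We prove the lower bound with chains of confounders of arbitrary length, under a prior that makes the relevant conditional law exactly Gaussian.

Section 2 contains the model and the results, and Section 3 concludes. Appendix A gives two extensions, and Appendix B gives the proofs.

We write $\|\cdot\|$ for the Euclidean or spectral norm, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Frobenius and nuclear norms, and $\langle H,G\rangle=\operatorname{tr}H^\top G$. For a function of frequency, $\|g\|_\infty=\sup_\lambda\|g(\lambda)\|$. The $i$th unit vector is $\mathbf e_i$. Constants $c,C>0$ may change between lines and depend only on the fixed parameters $\beta,L,\epsilon,\kappa$ introduced below. Throughout, $T$ is sufficiently large.

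## 2 Setup and Asymptotic Properties

### 2.1 Data Generating Process

We observe $x_1,\dots,x_T\in\mathbb R^N$ from

$$x_t=\sum_{\ell\ge0}B_\ell\varepsilon_{t-\ell}.\tag{2.1}$$

Put $B(\zeta)=\sum_\ell B_\ell\zeta^\ell$, $\Gamma_\ell=E[x_tx_{t-\ell}^\top]$ and $\mathcal F_t=\sigma(\varepsilon_s:s\le t)$. The spectral density is $f(\lambda)=\sum_\ell\Gamma_\ell e^{\mathrm i\ell\lambda}=B(e^{\mathrm i\lambda})B(e^{\mathrm i\lambda})^*$. Fix $\beta>1/2$ and $L\ge2$.

**Assumption 1.** The $\varepsilon_{it}$ are independent, with mean zero, variance one and $E\exp(\varepsilon_{it}^2/L^2)\le2$. The families $\{x_s\}_{s\le t}$ and $\{\varepsilon_s\}_{s\le t}$ have the same closed linear span.

**Assumption 2.** We have $L^{-1}I\preceq f(\lambda)\preceq LI$. For each $p\ge1$, some matrix trigonometric polynomial $f_p$ of degree less than $p$ satisfies $\|f-f_p\|_\infty\le Lp^{-\beta}$.

Let $\mathcal P$ be the class of these processes. By the Wold decomposition, it contains every centred stationary Gaussian process satisfying Assumption 2.

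**Example 1.** Assumption 2 holds for some $L$ if $\sum_\ell(1+\ell)^\beta\|B_\ell\|$ and $\sup_{|\zeta|\le1}\|B(\zeta)^{-1}\|$ are bounded uniformly in $N$. Every entry of every $B_\ell$ may be nonzero. The case $\beta=1$ is the summability condition in Assumption A1 of Gao, Liu and Peng (2026).

For unit vectors $a,d$ and a horizon $h\ge1$, the target is

$$\theta=a^\top B_hB_0^{-1}d.$$

For $a=\mathbf e_i$ and $d=\mathbf e_j$, this is the coefficient on $x_{jt}$ in the projection of $x_{i,t+h}$ on the entire present and past.

### 2.2 The Minimax Rate

For integers $k\ge1$ and real $P\ge1$, define

$$\mu_k(P)=P^{-(k-1)\beta}(P\vee h)^{-\beta},\qquad \nu_k(P)=T^{-1/2}(NP/T)^{(k-1)/2},$$

$$R=\sup_{k,P}\ \min\{\mu_k(P),\nu_k(P)\}.\tag{2.2}$$

Think of a chain of $k$ covariances linking the impulse to the outcome through past variables, at lags of order $P$. The chain can contribute $\mu_k(P)$ to $\theta$, and an unbiased estimate of it has standard deviation $\nu_k(P)$.

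Since $\mu_k$ decreases and $\nu_k$ does not, solving $\mu_k=\nu_k$ gives

$$R=h^{-\beta}\wedge\sup_{k\ge1}\min\left\{\Big(\frac{N^{k-1}}{T^k}\Big)^{\frac{k\beta}{2k\beta+k-1}},\ \Big(\frac{N^{k-1}}{hT^k}\Big)^{\frac{\beta}{2\beta+1}}\right\}.\tag{2.3}$$

**Theorem 1.** Fix $\epsilon\in(0,1)$. Let $1\le h\le T/2$, and let either $2\le N\le T^{1-\epsilon}$ or $N\ge T^{1+\epsilon}$.

1. For all unit vectors $a,d$, there is an estimator such that
$$\sup_{\mathcal P}\Pr\{|\hat\theta-\theta|>R(\log T)^C\}\le 2/T.$$
2. For $a=\mathbf e_1$ and $d=\mathbf e_2$, every estimator $\tilde\theta$ satisfies
$$\Pr\{|\tilde\theta-\theta|\ge cR\}\ge1/3$$
under some Gaussian member of $\mathcal P$.

Applied to midpoints, part 2 also bounds the length of every uniformly valid 95% confidence interval from below.

Take $h$ fixed and $N=T^\gamma$ with $\gamma<1$. Put $\gamma_0=0$ and

$$\gamma_k=1-\frac1{k\{(k+1)(2\beta+1)-2\}}.$$

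Comparing consecutive terms of (2.3) shows that

$$R\asymp T^{-k\beta\{k-(k-1)\gamma\}/(2k\beta+k-1)}\qquad\text{for }\gamma_{k-1}\le\gamma\le\gamma_k .$$

For $\beta=1$ this reads:

| $\gamma$ | $[0,\frac34]$ | $[\frac34,\frac{13}{14}]$ | $[\frac{13}{14},\frac{29}{30}]$ | $\cdots$ | $\uparrow1$ | $>1$ |
|---|---|---|---|---|---|---|
| $R$ | $T^{-1/2}$ | $T^{-2(2-\gamma)/5}$ | $T^{-3(3-2\gamma)/8}$ | $\cdots$ | $T^{-1/3}$ | $1$ |

For comparison, a regression can use at most $p=T/N$ lags. Its truncation bound $p^{-2\beta}$ has an exponent tending to zero as $\gamma\uparrow1$.

### 2.3 Estimation

For a sequence $v=(v_j)_{j\in\mathbb Z}$ in $\mathbb R^N$, write $v[z]_t=\sum_jv_j^\top z_{t-j}$ and $v(\lambda)=\sum_jv_je^{-\mathrm ij\lambda}$. The symbols $\|v\|_2$ and $\langle w,v\rangle$ refer to $\ell^2$, so $\|v\|_2\le\|v\|_\infty$.

A matrix sequence $G$ acts by $(Gv)_i=\sum_jG_{j-i}v_j$. This multiplies $v(\lambda)$ by $G(\lambda)=\sum_\ell G_\ell e^{\mathrm i\ell\lambda}$. The projection $\Pi$ sets the entries with $j<0$ to zero.

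Let $\hat A$ be a real matrix polynomial that is invertible on the closed unit disc. Put

$$\hat B=\hat A^{-1},\qquad z_t=\sum_\ell\hat A_\ell x_{t-\ell},\qquad \Delta=\hat Af\hat A^*-I.$$

For fixed $\hat A$, the process $z$ has spectral density $I+\Delta$. Define two filters, each zero at all other indices:

$$\omega_0=\hat A_0d,\qquad \psi^\infty_j=\hat B_{j+h}^\top a\quad(-h\le j<0).$$

They approximate the shock and the forecast error,

$$s_t=(B_0^{-1}d)^\top\varepsilon_t,\qquad \xi_t=\sum_{\ell<h}a^\top B_\ell\varepsilon_{t+h-\ell}.$$

**Proposition 1.** If $\|\Delta\|_\infty<1$, then

$$\theta=a^\top\hat B_h\hat A_0d+\sum_{k\ge1}(-1)^{k-1}\langle\omega,(\Pi\Delta)^k\psi^\infty\rangle.\tag{2.4}$$

Moreover, $s_t=\omega^\circ[z]_t$ and $\xi_t=\psi^\circ[z]_t$, where $\omega^\circ=(I+\Pi\Delta)^{-1}\omega$ and $\psi^\circ=(I+\Pi\Delta)^{-1}\psi^\infty$.

We estimate (2.4) term by term. Let $N\le T^{1-\epsilon}$, fix $0<\kappa\le\min(\epsilon,2\beta-1)/8$, and put

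$$n=\lfloor T/\log T\rfloor,\quad b=\lceil T^\kappa\rceil,\quad q=b^2,\quad \rho=b^{-1/2},\quad K=\lceil2/\kappa\rceil .$$

*Step 1: pilot.* For $0\le\ell<b$, let

$$\tilde\Gamma_\ell=\tilde\Gamma_{-\ell}^\top=(n-b)^{-1}\sum_{t=b+1}^nx_tx_{t-\ell}^\top,\qquad \tilde f=\sum_{|\ell|<b}\tilde\Gamma_\ell e^{\mathrm i\ell\lambda}.$$

If $\tilde f$ is not positive definite, report $\hat\theta=0$. Otherwise, let $\hat g$ be the Fejér mean of $\tilde f^{-1}$ of degree less than $b$. Factor $\hat g=\hat A^*\hat A$, with $\hat A$ of degree less than $b$ and invertible on the closed disc (Lemma B1). Let $\psi$ be $\psi^\infty$ with the entries $j\ge q-h$ set to zero.

*Step 2: local projection.* With $\mathcal T_0=(2n,T-h]$, let

$$\hat\tau_1=|\mathcal T_0|^{-1}\sum_{t\in\mathcal T_0}\omega[z]_t\,\psi[z]_t .$$

*Step 3: higher-order corrections.* For an interval $\mathcal T$, put

$$\hat\Delta_\ell(\mathcal T)=|\mathcal T|^{-1}\sum_{t\in\mathcal T}z_tz_{t-\ell}^\top-1\{\ell=0\}I.$$

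Define the blocks $\mathcal T_r=(t_r+2n,t_r+3n]$, where $t_r=(4r-3)n$ and $r=1,\dots,K$.

Let $P_j=2^jq$. The superscript $[j]$ keeps the lags $|\ell|\le q$ if $j=0$, and the lags $P_j/2<|\ell|\le P_j$ if $j\ge1$. Put $W_0=1$ and $W_j=P_j$ for $j\ge1$. Given a cutoff $\Lambda\in[1,n]$, let

$$\mathcal J_k=\Big\{(j_1,\dots,j_k):\prod_iW_{j_i}\le\Lambda\Big\}.$$

For an element of $\mathcal J_k$, let $i^*$ be the first position of its largest entry. Assign the blocks $\mathcal T_1,\dots,\mathcal T_k$, in this order, to the positions

$$1,\ 2,\ \dots,\ i^*-1,\quad k,\ k-1,\ \dots,\ i^*+1,\quad i^*.\tag{2.5}$$

Let $\hat G_i$ be $\hat\Delta^{[j_i]}$ computed on the block assigned to position $i$. The estimator is

$$\hat\theta=a^\top\hat B_h\hat A_0d+\hat\tau_1+\sum_{k=2}^K(-1)^{k-1}\sum_{\mathcal J_k}\langle\omega,\Pi\hat G_1\Pi\hat G_2\cdots\Pi\hat G_k\psi\rangle .\tag{2.6}$$

A factor $\hat G_i$ may contain far more than $T$ coefficients per equation, and it need not be consistent in norm. The order (2.5) ensures that each factor is applied only to vectors built from earlier data.

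**Theorem 2.** Let $N\le T^{1-\epsilon}$ and $1\le h\le T/2$. Put

$$V(\Lambda)=\sup\{\nu_k(P):2\le k\le K,\ P\ge1,\ \mu_k(P)>\Lambda^{-\beta}\},$$

with $\sup\emptyset=0$. For every member of $\mathcal P$, with probability at least $1-1/T$,

$$\Big|\hat\theta-\theta-\frac1{|\mathcal T_0|}\sum_{t\in\mathcal T_0}s_t\xi_t\Big|\le C(\log T)^{4K}\big\{\Lambda^{-\beta}+V(\Lambda)+\rho T^{-1/2}\big\}.$$

### 2.4 Asymptotic Distribution

Put $\Lambda_*=(T/N)\{(T/N)\vee h\}$ and $\hat\sigma=\|\omega\|_2\|\psi\|_2$.

**Theorem 3.** Let $N\le T^{1-\epsilon}$ and $1\le h\le T/2$, both possibly depending on $T$.

1. Suppose $\Lambda_*\ge T^{1/(2\beta)}(\log T)^{30K}$, and take $\Lambda=n\wedge\Lambda_*(\log T)^{-20K}$. Then, uniformly over $\mathcal P$ and over $a,d$,
$$\sqrt{|\mathcal T_0|}\,(\hat\theta-\theta)/\hat\sigma\xrightarrow{D}\mathcal N(0,1).$$
2. Suppose $\Lambda_*=o(T^{1/(2\beta)})$. Then $\sqrt TR\to\infty$, and no estimator of $\mathbf e_1^\top B_hB_0^{-1}\mathbf e_2$ is uniformly root-$T$ consistent.

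The tuning in part 1 uses only a lower bound on $\beta$. The limiting variance is $\sigma^2=\operatorname{Var}(s_t)\operatorname{Var}(\xi_t)$. This is the variance of the infeasible LP that knows the true shock and the true forecast error, so the dimension has no first-order cost in this region.

## 3 Conclusion

Sparsity is not needed for root-$T$ impulse response inference until $N$ nears $T^{1-1/(4\beta)}$, and long horizons move this boundary outward. Beyond it, ever longer chains of confounders determine the rate.

The results have limits. The bounds match only up to logarithms, and the window $T^{1-\epsilon}<N<T^{1+\epsilon}$ is not treated. Optimality refers to $\mathcal P$, and smaller classes may admit better rates. We assume stationarity and sub-Gaussian innovations, so our theorems do not contain the sparse, finite-moment results of Gao, Liu and Peng (2026). The tuning is chosen for the proofs, and we make no claim about finite-sample performance.

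## Appendix A: Additional Results

### A.1 Pervasive factors

For invertible $M$, replace $(x_t,a,d)$ by $(Mx_t,M^{-\top}a,Md)$. This leaves $\theta$ unchanged and rotates $z_t,\omega,\psi$ by one orthogonal matrix. Hence $\hat\theta$ and $\hat\sigma$ are unchanged. The studentized statistic is also unaffected by rescaling $a$ and $d$. So Theorem 3.1 holds whenever $Mx_t$ lies in $\mathcal P$ for some unknown $M$.

For example, let $x_t=\Phi F_t+v_t$, where $(F_t,v_t)$ is Gaussian and satisfies Assumption 2, and $\Phi$ is arbitrary. Take $M=(I+\Phi\Phi^\top)^{-1/2}$. Then $M(\Phi,I)$ has orthonormal rows, so $Mx_t$ lies in $\mathcal P$. Factors of any strength are therefore allowed.

### A.2 Recursive identification

Suppose $B_0$ is lower triangular. Delay by one period the variables and innovations ordered after $j$. The new process satisfies Assumptions 1 and 2 with a larger $L$. Its targets with $d=\mathbf e_j$ are the structural responses $B_{h,ij}/B_{0,jj}$, with the horizon shifted by one for the delayed outcomes.

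## Appendix B: Proofs

An event is *likely* if its probability is $1-O(T^{-5})$, uniformly over $\mathcal P$. We never intersect more than $T^3$ likely events. Our choice of $\kappa$ gives

$$b^3(N+\log T)=o(n),\qquad b^2n^{-2\beta}T\to0,\qquad q\le\rho\sqrt n.\tag{B.1}$$

### B.1 Proofs of the Main Results

**Proof of Proposition 1.** The processes $z$ and $x$ have the same past. We have $a^\top x_{t+h}=v[z]_t$, where $v_j=\hat B_{j+h}^\top a$ for $j\ge-h$. Thus $v=\Pi v+\psi^\infty$.

The projection of $v[z]_t$ on $\{z_s\}_{s\le t}$ is $\pi[z]_t$, where $\pi=\Pi\pi$ solves $\Pi(I+\Delta)(v-\pi)=0$. Hence

$$\pi=\Pi v+(I+\Pi\Delta)^{-1}\Pi\Delta\psi^\infty.$$

The residual is $\xi_t$, and its filter is $v-\pi=\psi^\circ$.

Next, $\operatorname{Cov}(z_{t-j},s_t)=\omega_j$ for $j\ge0$, and $s_t$ lies in the span of $\{z_s\}_{s\le t}$. This gives $s_t=\omega^\circ[z]_t$ and

$$\theta=\operatorname{Cov}(a^\top x_{t+h},s_t)=\langle\omega,\pi\rangle.$$

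Expanding the inverse gives (2.4). ∎

**Proof of Theorem 2.** We work on the event of Lemma B3. There $\|\omega\|_\infty\le C$, $\|\psi\|_2\le C$ and $\|\psi\|_\infty\le C\log T$, the last by Lemma B1(b).

*Step 1: truncation.* Replacing $\psi^\infty$ by $\psi$ and dropping the terms $k>K$ changes (2.4) by $O(1/T)$.

For $2\le k\le K$, expand each $\Delta$ as $\sum_j\Delta^{[j]}$. For $r\ge0$, at most $C(r+\log T)^k$ index vectors satisfy $2^r\Lambda<\prod_iW_{j_i}\le2^{r+1}\Lambda$. By Lemma B3, each contributes at most $C(r+\log T)^k(2^r\Lambda)^{-\beta}$. The terms outside the sets $\mathcal J_k$ therefore total at most $C(\log T)^{2K}\Lambda^{-\beta}$.

*Step 2: one random factor.* Fix an element of $\mathcal J_k$ with $k\ge2$, and write $G_i=\Delta^{[j_i]}$ and $p_i=P_{j_i}$. Then $p_i\le n$ for all $i$, and $p_i\le\sqrt n$ for $i\ne i^*$. A factor computed on $\mathcal T_r$ is $\mathcal F_{t_{r+1}}$-measurable, and Lemma B4 applies to it with $t_0=t_r$.

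The filter $\psi$ vanishes outside $[-h,q-h)$. So both the true and the estimated term are zero unless $\sum_ip_i\ge h-q$. We may therefore assume $h\le(K+1)p_{i^*}$.

Suppose $\hat G_i$ uses $\mathcal T_r$, and let $v$ be $\mathcal F_{t_r}$-measurable with support in $[-CT,CT]$. Fix $\lambda$. The $l$th coordinate of $(\hat G_i-G_i)(\lambda)v(\lambda)$ has the form in Lemma B4, with

$$H_\ell=e^{\mathrm i\ell\lambda}\mathbf e_lv(\lambda)^\top$$

on at most $2p_i+1$ lags. Treating real and imaginary parts separately, it is likely to be at most $C\log T\sqrt{p_i/n}\,\|v\|_\infty$.

Take a union over the $N$ coordinates and over $O(T)$ equally spaced frequencies. By Bernstein's inequality, such a grid controls the supremum over $\lambda$. Applying $\Pi$ costs a factor $C\log T$. With Lemma B3 we obtain

$$\begin{aligned}\|\Pi\hat G_iv\|_\infty&\le C(\log T)^{5/2}\big(\rho+\sqrt{Np_i/T}\big)\|v\|_\infty,\\ \|\Pi G_iv\|_\infty&\le C(\log T)^2\rho\|v\|_\infty.\end{aligned}\tag{B.2}$$

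The same bounds hold for the adjoints.

*Step 3: a product of factors.* Replace the estimated factors by the true ones one at a time, latest block first. The error becomes a sum of $k$ terms $\langle w,(\hat G_i-G_i)v\rangle$, with

$$w=\Pi\tilde G_{i-1}^*\cdots\Pi\tilde G_1^*\omega,\qquad v=\Pi\tilde G_{i+1}\cdots\Pi\tilde G_k\psi .$$

Here $\tilde G_l=\hat G_l$ if its block precedes that of $\hat G_i$, and $\tilde G_l=G_l$ otherwise. By (2.5), each estimated factor in $w$ or $v$ acts on a sequence determined by earlier blocks, so (B.2) applies. The factor $\hat G_{i^*}$ appears in neither $w$ nor $v$.

Apply Lemma B4 with $H_\ell=\sum_jw_jv_{j+\ell}^\top$ on the lags kept by $[j_i]$. Parseval's identity and Cauchy–Schwarz give

$$\sum_\ell\|H_\ell\|_F^2\le\|w\|_\infty^2\|v\|_\infty^2,\qquad \|H_\ell\|_*\le\|w\|_2\|v\|_2.$$

At most $C\sqrt n$ of the $H_\ell$ are nonzero. For $i\ne i^*$, this holds because $p_i\le\sqrt n$. For $i=i^*$, it holds because $w$ and $v$ are supported on intervals of length $C\sqrt n$.

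The term is thus at most $C(\log T)^{3/2}T^{-1/2}\|w\|_\infty\|v\|_\infty$. Multiplying out (B.2) bounds it by

$$C(\log T)^{5k/2}\max_{\mathcal S}\ \rho^{k-1-|\mathcal S|}\,T^{-1/2}\prod_{l\in\mathcal S}\sqrt{Np_l/T},\tag{B.3}$$

where $\mathcal S$ ranges over sets of positions other than $i^*$. Since $\sqrt{Nq/T}\le\rho$, only sets with all $j_l\ge1$ matter. The empty set gives at most $\rho T^{-1/2}$.

For a set of size $m\ge1$, let $\bar p\ge q$ be the geometric mean of its $p_l$. Then $\bar p^{\,m}p_{i^*}\le\Lambda$ and $\bar p\vee h\le(K+1)p_{i^*}$. Hence $P=\bar p/(K+2)\ge1$ satisfies $P^m(P\vee h)<\Lambda$, that is, $\mu_{m+1}(P)>\Lambda^{-\beta}$. This set therefore gives at most $C\nu_{m+1}(P)\le CV(\Lambda)$.

There are $O((\log T)^K)$ index vectors. So all terms with $k\ge2$ have total sampling error at most $C(\log T)^{4K}\{V(\Lambda)+\rho T^{-1/2}\}$.

*Step 4: the first-order term.* Apply Lemma B4 with $t_0=n$ and $H_\ell=\omega_0\psi_\ell^\top$. At most $q$ of these matrices are nonzero, so

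$$\hat\tau_1-\langle\omega,\Delta\psi\rangle=|\mathcal T_0|^{-1}(\varepsilon^\top M\varepsilon-\operatorname{tr}M)+O(q\log T/T).\tag{B.4}$$

Let $\Theta=\hat AB$, so that $w[z]_t=(\Theta^*w)[\varepsilon]_t$ and $\|\Theta\|_\infty\le C$. Let $M(w,v)$ be the matrix of $\sum_{t\in\mathcal T_0}w[z]_tv[z]_t$ as a form in the innovations. It is bilinear in $(w,v)$, and

$$\|M(w,v)\|_F\le\sqrt T\min\{\|\Theta^*w\|_2\|\Theta^*v\|_\infty,\ \|\Theta^*w\|_\infty\|\Theta^*v\|_2\}.$$

The matrix $M$ is the principal submatrix of $M(\omega,\psi)$ on dates after $n$. By Proposition 1, $M^\circ=M(\omega^\circ,\psi^\circ)$ is the matrix of $\sum_{\mathcal T_0}s_t\xi_t$. It is supported on those dates and has zero diagonal. Also,

$$\|\omega^\circ-\omega\|_2+\|\psi^\circ-\psi\|_2\le C\rho,\qquad \|\Theta^*\omega^\circ\|_\infty=\|B_0^{-1}d\|\le C.\tag{B.5}$$

The identity $M(\omega,\psi)-M^\circ=M(\omega-\omega^\circ,\psi)+M(\omega^\circ,\psi-\psi^\circ)$ now gives $\|M-M^\circ\|_F\le C\rho\sqrt T\log T$.

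By Lemma B1(a), conditionally on $\mathcal F_n$, replacing $M$ by $M^\circ$ in (B.4) costs at most $C(\log T)^2\rho T^{-1/2}$. The remainder in (B.4) is no larger, by (B.1). Adding the errors of Steps 1, 3 and 4 completes the proof. ∎

**Proof of Theorem 1.1.** If $N\ge T^{1+\epsilon}$ or $h^{-\beta}\le T^{-1/2}$, then $R=h^{-\beta}$. Take $\hat\theta=0$ and use Lemma B2.

Otherwise $T^{-1/2}\le R\le1$. Take $\Lambda=R^{-1/\beta}$, which lies in $[1,n]$ because $\beta>1/2$. By (2.2), $\mu_k(P)>R$ forces $\nu_k(P)\le R$, so $V(\Lambda)\le R$. Lemma B1(a) shows that the average of $s_t\xi_t$ is likely to be $O(T^{-1/2}\log T)$. Theorem 2 finishes the proof. ∎

**Proof of Theorem 1.2.** We use one standard fact. Two centred Gaussian laws whose covariance eigenvalues lie in $[1/2,2]$ have Kullback–Leibler divergence at most $C$ times the squared Frobenius distance between the covariances.

*Step 1: reductions.* Let $\delta=c(h^{-\beta}\wedge T^{-1/2})$, and consider

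$$f=I\pm\delta(\mathbf e_1\mathbf e_2^\top e^{\mathrm ih\lambda}+\mathbf e_2\mathbf e_1^\top e^{-\mathrm ih\lambda}).$$

Both densities satisfy Assumption 2, and their divergence is at most $CT\delta^2$. Proposition 1 with $\hat A=I$ gives $\theta=\pm\delta+O(\delta^2)$. For small $c$, this proves the bound with $h^{-\beta}\wedge T^{-1/2}$ in place of $R$. It covers every term of (2.2) that is at most $T^{-1/2}$.

If $N\le T^{1-\epsilon}$, a larger term has $P>T/N$ and $P^{k\beta}<\sqrt T$, hence $2\le k\le1/(2\beta\epsilon)$. If $N\ge T^{1+\epsilon}$, the supremum is attained at $P=1$ and $k=1+\lceil1/\epsilon\rceil$. In that case we may assume $N\le T^2$, by padding with white noise.

It remains to prove the bound $c\min\{\mu_k(P),\nu_k(P)\}$ for bounded $k\ge2$ and $T/N\le P\le\sqrt T$.

We choose a small constant $\eta$, and then a smaller constant $c_0$. Put

$$D=\lfloor(N-2)/(k-1)\rfloor,\qquad m=\lceil6T/P\rceil,\qquad \tau=\lceil P/\eta\rceil.$$

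Multiplying $P$ by a constant and rounding, we may assume that $P$ is an integer, $P\le C\sqrt T$ and $m\le\eta D$. This affects only the constant in the bound. Set

$$\delta=\delta_1=\dots=\delta_{k-1}=c_0P^{-\beta},\qquad \delta_k=c_0(P\vee h)^{-\beta}\min\{1,\nu_k/\mu_k\}.$$

Then $\bar\delta=\prod_i\delta_i=c_0^k\min\{\mu_k,\nu_k\}$.

*Step 2: one batch of independent vectors.* Divide the coordinates into groups $0,\dots,k$ of sizes $1,D,\dots,D,1$. Any remaining coordinates are independent white noise.

Let $S$ be the symmetric tridiagonal matrix, indexed by $0,\dots,k$, with diagonal $1-2\delta$ and

$$S_{i-1,i}=\delta_i\quad(i<k),\qquad S_{k-1,k}=\pm\delta_k.$$

Then $Q=S^{-1}-I$ satisfies $0\preceq Q\preceq C\delta I$.

Let $u_0=u_k=1$ and $u_1,\dots,u_{k-1}\in\mathbb R^D$. Let $U$ be block diagonal with blocks $u_i$, and put $\Omega=U^\top U$. A *batch* consists of $m$ independent vectors from $\mathcal N(0,\Sigma)$, where

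$$\Sigma=(I+UQU^\top)^{-1}.$$

Give $u$ the prior density proportional to

$$\exp\Big(-\frac D2\sum_{0<i<k}\|u_i\|^2\Big)\det(I+Q\Omega)^{-m/2}.\tag{B.6}$$

This prior is the same for both signs.

The last factor in (B.6) is at most one. By Jensen's inequality, its mean under the Gaussian factor is at least $e^{-m\operatorname{tr}Q/2}\ge e^{-Cm\delta}$. The chi-square tail bound therefore gives

$$\Pr(\|\Omega-I\|>\eta)\le2k\,e^{Cm\delta-\eta^2D/8}\le2k\,e^{-\eta^2D/16}.$$

Take $P$ independent batches, indexed by $l=0,\dots,P-1$, with a common sign. Since $D\ge m\ge c\sqrt T$, all their parameters satisfy $\|\Omega-I\|\le\eta$ with probability $1-o(1)$. Call such parameters *good*.

With $\bar u_i=u_i/\|u_i\|$, the $(i,j)$ block of $\Sigma-I$ is $(\bar S-I)_{ij}\bar u_i\bar u_j^\top$, where

$$\bar S=(I+\Omega^{1/2}Q\Omega^{1/2})^{-1}=\Omega^{-1/2}(S^{-1}+\Omega^{-1}-I)^{-1}\Omega^{-1/2}.$$

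Always $0\prec\bar S\preceq I$. For good parameters, $\|\bar S-I\|\le C\delta$, and Lemma B5 gives

$$\bar S_{i-1,i}=S_{i-1,i}\{1+O(\eta)\},\qquad|\bar S_{ij}|\le C\eta\,\delta_{i+1}\cdots\delta_j\quad(j\ge i+2).\tag{B.7}$$

*Step 3: the sign cannot be detected.* Let $Y_i$ be the data matrix of group $i$ in a batch, with $m$ rows. The determinant in (B.6) cancels the normalizing constant of the likelihood. So the joint density of $(Y,u)$ is proportional to

$$\exp\Big(-\frac12\sum_i\|Y_i\|_F^2-\frac D2\sum_{0<i<k}\|u_i\|^2-\frac12\,\mathsf y^\top(Q\otimes I_m)\mathsf y\Big),$$

where $\mathsf y=(Y_0,Y_1u_1,\dots,Y_{k-1}u_{k-1},Y_k)$.

Condition on the middle matrices $Y_1,\dots,Y_{k-1}$, and put $\Xi_i=Y_iY_i^\top/D$. Without the last term in the exponent, $\mathsf y$ would be Gaussian with covariance $\operatorname{diag}(I,\Xi_1,\dots,\Xi_{k-1},I)$. With it, $\mathsf y$ is exactly centred Gaussian with covariance

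$$(S^{-1}\otimes I_m+E)^{-1},\qquad E=\operatorname{diag}(0,\Xi_1^{-1}-I,\dots,\Xi_{k-1}^{-1}-I,0).\tag{B.8}$$

Changing the sign amounts to $Y_k\mapsto-Y_k$. The middle matrices thus have the same law under both signs. The two conditional laws of $(Y_0,Y_k)$ differ only in the sign of the $(0,k)$ block of (B.8).

Given $u$, we can write

$$Y_iY_i^\top=ZZ^\top+(\bar S_{ii}-1)(Z\bar u_i)(Z\bar u_i)^\top,$$

with $Z$ an $m\times D$ standard Gaussian matrix. By Lemma B1(e), $\|E\|\le C\sqrt{m/D}\le1/10$ in all batches, with probability $1-o(1)$.

On this event, Lemma B5 bounds the spectral norm of the $(0,k)$ block by $C\bar\delta(m/D)^{(k-1)/2}$. The conditional divergence, summed over the batches, is then at most

$$CPm\,\bar\delta^2(m/D)^{k-1}\le C\bar\delta^2/\nu_k^2\le Cc_0^{2k}.$$

By Pinsker's inequality, the two mixture laws of the batches are within $1/4$ in total variation when $c_0$ is small.

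*Step 4: a stationary process.* Fix good parameters. Let $\phi:\mathbb R\to[0,1]$ be smooth and not identically zero, with compact support in $(0,1)$. Put $\phi_l(\lambda)=\phi(P|\lambda|/\pi-l)$ on $[-\pi,\pi]$.

Let $y_t$ be Gaussian with spectral density $I+\Delta^\circ$, where

$$\Delta^\circ=\sum_l\phi_l\,(\Sigma^{(l)}-I).$$

Define $x$ by shifting the groups in time. Put $x_{2t}=y^{(0)}_t$ and $x_{1t}=y^{(k)}_{t-h}$, and let the middle groups of $x_t$ be $y^{(i)}_{t+\tau}$.

The shifts multiply the blocks of the spectral density by complex exponentials and leave its eigenvalues in $[1/2,1]$. By (B.7), the off-diagonal blocks of $f$ that involve group $k$ have $r$th derivatives bounded by $C_r\delta_k(h+\tau)^r$. All other blocks of $f-I$ have $r$th derivatives bounded by $C_r\delta\tau^r$.

Both $\delta\tau^\beta$ and $\delta_k(h+\tau)^\beta$ are at most $Cc_0\eta^{-\beta}$. Use the bound for $r=0$, and Jackson's inequality for $r=\lceil\beta\rceil$. This gives Assumption 2 when $c_0$ is small.

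The sample involves $y$ on an interval of length at most $2T$. Compare $y$ with the circularly stationary Gaussian sequence of period $4T$ whose spectral matrices are $I+\Delta^\circ(2\pi r/4T)$. Their covariances on this interval differ only through the Fourier coefficients of $\Delta^\circ$ at lags $|\ell|\ge2T$.

These coefficients are $O((P/|\ell|)^r)$ for every $r$, so their norms sum to $O(T^{-3})$. Since $NT\le T^3$, the two laws are within $o(1)$ in total variation.

The function $\Delta^\circ$ is real and even. Hence the real discrete Fourier transform of the circular sequence consists of independent vectors, each with covariance $I$ or $I+\phi_l(\lambda)(\Sigma^{(l)}-I)$. At most $m$ vectors belong to each $l$. Each can be generated as

$$\sqrt{\phi_l(\lambda)}\,Y+\sqrt{1-\phi_l(\lambda)}\,Z,$$

with $Y$ from batch $l$ and $Z$ an independent standard Gaussian vector.

Up to an error $o(1)$, the sample is therefore obtained from the batches by a randomization that does not depend on the parameters.

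*Step 5: the sign determines $\theta$.* Let $\Pi^\circ$ keep the indices $j\ge0$ in group $0$, the indices $j\ge-\tau$ in the middle groups, and the indices $j\ge h$ in group $k$. Let $\iota_0$ and $\iota_k$ be the unit sequences at $j=0$ in groups $0$ and $k$. Proposition 1 with $\hat A=I$, written in terms of $y$, reads

$$\theta=\sum_{r\ge1}(-1)^{r-1}\langle\iota_0,(\Pi^\circ\Delta^\circ)^r\iota_k\rangle .$$

Expand the $r$th term over the at most $(k+1)^r$ walks from group $k$ to group $0$. At most $k$ steps of a walk reach a new minimum. By (B.7), these steps together contribute a factor of at most $C\bar\delta$. Every other step contributes at most $C\delta$.

The walks with $r>k$ thus total $O(\delta\bar\delta)$. A walk with $r\le k$, other than $k,k-1,\dots,0$, must jump over a group. These walks total $O(\eta\bar\delta)$.

Up to $O(\eta\bar\delta)$, the remaining walk gives

$$\pm\bar\delta\,\langle\iota_0,\Pi^\circ J_1\cdots\Pi^\circ J_k\iota_k\rangle,\qquad J_i=\sum_l\phi_l\,\bar u^{(l)}_{i-1}\bar u^{(l)\top}_i .$$

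Here $\|J_i\|_\infty\le1$. The $\phi_l$ have disjoint supports, so

$$J_{i+1}\cdots J_k\iota_k=\sum_l\phi_l^{k-i}\bar u_i^{(l)}.$$

The derivative of this function is at most $CP$. By Parseval's identity, its coefficients at $j<-\tau$ have $\ell^2$ norm at most $CP/\tau\le C\eta$.

Removing the projections one at a time therefore costs $O(\eta)$. Without them, the inner product equals $\int_0^1\phi^k$. Hence

$$\theta=\pm(-1)^{k-1}\bar\delta\Big\{\int_0^1\phi^k+O(\eta+\delta)\Big\}.$$

For small $\eta$ and $c_0$, the quantity in braces exceeds a positive constant.

The sign of any estimator now defines a test between the two mixtures. By Steps 3 and 4, its two error probabilities sum to at least $3/4-o(1)$. So for some good parameters, $|\tilde\theta-\theta|\ge c\bar\delta$ with probability at least $1/3$. ∎

**Proof of Theorem 3.** (1) Suppose $k\ge2$ and $\mu_k(P)>\Lambda^{-\beta}$. Then $P(P\vee h)<\Lambda_*(\log T)^{-20K}$. This forces $P<T/N$, and then $(NP/T)^2\le(\log T)^{-20K}$. Hence

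$$V(\Lambda)\le T^{-1/2}(\log T)^{-5K},\qquad \Lambda^{-\beta}\le n^{-\beta}+T^{-1/2}(\log T)^{-5K}.$$

The remainder in Theorem 2 is therefore $o(T^{-1/2})$.

The matrix $M^\circ$ is strictly triangular in time. It satisfies $\|M^\circ\|_F^2=|\mathcal T_0|\sigma^2$ and, by Lemma B1(b), $\|M^\circ\|\le C\log T$. By Lemma B2, $\sigma^2\ge L^{-2}$. Applying Lemma B1(d) to the symmetrized matrix gives

$$|\mathcal T_0|^{-1/2}\sum_{\mathcal T_0}s_t\xi_t/\sigma\xrightarrow{D}\mathcal N(0,1)$$

along every sequence of models.

Finally,

$$\sigma^2=\langle\omega^\circ,(I+\Delta)\omega^\circ\rangle\,\langle\psi^\circ,(I+\Delta)\psi^\circ\rangle.$$

By (B.5), this equals $\hat\sigma^2+O(\rho)$.

(2) Put $\varrho=\Lambda_*T^{-1/(2\beta)}\to0$ and $P=\varrho^{-1/4}T/N$. Then $\sqrt T\mu_2(P)\ge\varrho^{-\beta/2}$ and $\sqrt T\nu_2(P)=\varrho^{-1/8}$. Apply Theorem 1.2. ∎

### B.2 Proofs of the Preliminary Lemmas

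**Lemma B1 (known results).**

(a) (Rudelson and Vershynin, 2013.) Under Assumption 1, for deterministic $w$ and $M$, each of the bounds
$$|w^\top\varepsilon|\le C\sqrt u\,\|w\|,\qquad|\varepsilon^\top M\varepsilon-\operatorname{tr}M|\le C(\sqrt u\,\|M\|_F+u\|M\|)$$
fails with probability at most $2e^{-u}$. Infinite sums are covered by taking limits.

(b) (Zygmund, 2002, Chapters II and III.) The following facts extend from scalar to vector and matrix functions, with dimension-free constants, because they are proved with scalar kernels.

- Keeping the Fourier coefficients in an interval of length $p$ multiplies $\|g\|_\infty$ by at most $C\log(2+p)$.
- A polynomial of degree $p$ satisfies $\|g'\|_\infty\le p\|g\|_\infty$ (Bernstein).
- A smooth $g$ is within $C_r\|g^{(r)}\|_\infty p^{-r}$ of a polynomial of degree less than $p$ (Jackson).
- Approximability at rate $p^{-1/2}$ implies Hölder continuity of order $1/2$. The Fejér means of such a function converge at rate $p^{-1/2}$.

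(c) (Rosenblum, 1968.) A positive definite matrix trigonometric polynomial with real coefficients equals $A^*A$ on the circle. Here $A$ is a real matrix polynomial of the same degree that is invertible on the closed disc. It is unique up to a left orthogonal factor.

(d) (de Jong, 1987, Theorem 5.2.) Suppose $M$ is symmetric with zero diagonal and $\|M\|/\|M\|_F\to0$. Under Assumption 1, $\varepsilon^\top M\varepsilon/(\sqrt2\|M\|_F)\xrightarrow{D}\mathcal N(0,1)$.

(e) (Davidson and Szarek, 2001.) For $m\le D$, the singular values of an $m\times D$ standard Gaussian matrix lie within $2\sqrt m$ of $\sqrt D$, with probability at least $1-2e^{-m/2}$. A standard Gaussian vector in $\mathbb R^m$ has norm at most $2\sqrt m$, with probability at least $1-e^{-m/2}$.

**Lemma B2.** For $g\ge1$ and finitely many vectors $\alpha_t$ with $t\ge t_0+g$,

$$\operatorname{Var}\Big(\sum_t\alpha_t^\top E[x_t\mid\mathcal F_{t_0}]\Big)\le L^3g^{-2\beta}\sum_t\|\alpha_t\|^2 .$$

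Moreover, $L^{-1}I\preceq B_0B_0^\top\preceq LI$ and $|\theta|\le Ch^{-\beta}$.

*Proof.* The conditional expectation is the linear projection on $\{x_s\}_{s\le t_0}$. Let $X=\sum_{s\le t_0}\gamma_s^\top x_s$ have variance one, so that $\|\gamma\|_2^2\le L$. Its covariance with $\sum_t\alpha_t^\top x_t$ involves only lags of size at least $g$. It is therefore unchanged when $f$ is replaced by $f-f_g$, and so it is at most $Lg^{-\beta}\|\alpha\|_2\|\gamma\|_2$. Take the supremum over $X$.

Every linear prediction error for $w^\top x_t$ has variance at least $\|w\|^2/L$. Also $B_0B_0^\top\preceq\Gamma_0\preceq LI$. The last claim follows from $\theta=\operatorname{Cov}(E[a^\top x_{t+h}\mid\mathcal F_t],s_t)$. ∎

**Lemma B3.** On a likely event in $\mathcal F_n$,

$$\|\hat A\|_\infty+\|\hat B\|_\infty\le C,\qquad\|\hat B_\ell\|\le Ce^{-c\ell/b},\qquad\|\Delta\|_\infty\le C\rho,$$

and $\|\Delta^{[j]}\|_\infty\le C\min\{\rho,W_j^{-\beta}\}\log P_j$ for all $j$.

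*Proof.* For unit vectors $w,v$, the variable $w^\top\tilde\Gamma_\ell v$ is a quadratic form in $\varepsilon$. Its matrix has $\|M\|\le C/n$ and $\|M\|_F\le C/\sqrt n$. Apply Lemma B1(a) on $1/4$-nets of the sphere, each of size $9^N$. It is then likely that

$$\max_{|\ell|<b}\|\tilde\Gamma_\ell-\Gamma_\ell\|\le C\sqrt{(N+\log T)/n}.$$

Truncating $f$ at lag $b$ costs $Cb^{-\beta}\log b$. By (B.1), $\|\tilde f-f\|_\infty\le C\rho$.

The function $f^{-1}$ is Hölder continuous of order $1/2$, and Fejér means are contractions. Hence $\|\hat g-f^{-1}\|_\infty\le C\rho$. This bounds $\hat A$ and $\hat B$ on the circle. It also bounds $\Delta$, because $\hat Af\hat A^*$ and $f^{1/2}\hat gf^{1/2}$ have the same eigenvalues.

By the maximum principle, $\hat B$ is bounded on the disc. Bernstein's inequality and the maximum principle give $\|\hat A'(\zeta)\|\le Cb|\zeta|^b$ for $|\zeta|\ge1$. So $\hat B$ remains analytic and bounded on $|\zeta|\le1+c/b$. Cauchy's estimate gives the decay of $\hat B_\ell$.

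Lemma B1(b) gives $\|\Delta^{[j]}\|_\infty\le C\rho\log P_j$. For $j\ge1$, take $p=P_j/2-b\ge P_j/4$. The polynomial $\hat Af_p\hat A^*-I$ has degree less than $P_j/2$, and it is within $CP_j^{-\beta}$ of $\Delta$. Subtract it before applying Lemma B1(b) to obtain the other bound. ∎

**Lemma B4.** Let $t_0\ge n$, and let $\mathcal T$ be an interval of $m$ dates. Let the real matrices $H_\ell$ be $\mathcal F_{t_0}$-measurable. Suppose that $\mathcal T$ and $\mathcal T-\ell$ lie in $(t_0+n,T]$ whenever $H_\ell\ne0$.

Write $z_t=z_t^{\rm old}+z_t^{\rm new}$, where $z_t^{\rm old}=\sum_r\hat A_rE[x_{t-r}\mid\mathcal F_{t_0}]$. Let $M$ be the matrix of $\sum_{t\in\mathcal T}\sum_\ell z_t^{{\rm new}\top}H_\ell z_{t-\ell}^{\rm new}$ as a form in the innovations after $t_0$. Then it is likely that

$$\sum_\ell\langle H_\ell,\hat\Delta_\ell(\mathcal T)-\Delta_\ell\rangle=\frac{\varepsilon^\top M\varepsilon-\operatorname{tr}M}m+O\Big(\frac{\log T}m\sum_\ell\|H_\ell\|_*\Big),$$

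and that the first term on the right is at most

$$C\log T\Big(\frac1m\sum_\ell\|H_\ell\|_F^2\Big)^{1/2}.$$

*Proof.* Let $X^{\rm old}$ have rows $E[x_s\mid\mathcal F_{t_0}]^\top$ for $t_0+n/2<s\le T$. For unit vectors $\alpha,w$, the variable $\alpha^\top X^{\rm old}w$ is a linear form in $\varepsilon$. By Lemma B2, its variance is at most $Cn^{-2\beta}$. Lemma B1(a) and nets of sizes $9^T$ and $9^N$ show that $\|X^{\rm old}\|\le Cn^{-\beta}\sqrt T$ is likely.

Since $\sum_r\|\hat A_r\|\le Cb$, (B.1) now shows that the matrix $Z^{\rm old}$, with rows $z_t^{{\rm old}\top}$ for $t_0+n<t\le T$, satisfies $\|Z^{\rm old}\|\le1$.

Condition on $\mathcal F_{t_0}$ and split each product $z_tz_{t-\ell}^\top$ into four parts. The map from the new innovations to $(z_t^{\rm new})$ has norm at most $\|\hat AB\|_\infty\le C$.

- The old–old part is at most $m^{-1}\|Z^{\rm old}\|^2\sum_\ell\|H_\ell\|_*$.
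- Each of the two cross parts is a linear form in the new innovations. Its coefficient vector has norm at most $Cm^{-1}\|Z^{\rm old}\|\sum_\ell\|H_\ell\|_F$, so Lemma B1(a) bounds it as claimed.
- The new–new part is $\varepsilon^\top M\varepsilon/m$, with $\|M\|_F^2\le Cm\sum_\ell\|H_\ell\|_F^2$. Lemma B1(a) bounds its deviation from $\operatorname{tr}M/m$.

It remains to compare the means. By Lemma B2 and (B.1), $E[z_t^{\rm new}z_{t-\ell}^{{\rm new}\top}\mid\mathcal F_{t_0}]$ differs from $\Delta_\ell+1\{\ell=0\}I$ by at most $Cb^2n^{-2\beta}\le1/m$ in norm. This contributes at most $m^{-1}\sum_\ell\|H_\ell\|_*$. ∎

**Lemma B5.** Let $S$ be tridiagonal, with $0\prec S\preceq I$ and $|S_{l-1,l}|=\delta_l$. Let $E$ be block diagonal, with $\|E\|\le\eta\le1/10$. For $i<j$, the $(i,j)$ block of $(S^{-1}\otimes I+E)^{-1}$ differs from $S_{ij}I$ in norm by at most

$$C\,\delta_{i+1}\cdots\delta_j\,\eta^{\max(1,\,j-i-1)}.$$

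*Proof.* With $\mathbf S=S\otimes I$, the inverse equals $\sum_{r\ge0}(-\mathbf SE)^r\mathbf S$. The $(i,j)$ block of the $r$th term is a sum over at most $3^r$ walks from $i$ to $j$. Each walk has $r+1$ steps of length at most one.

There is no such walk unless $r\ge j-i-1$. Each walk crosses every edge between $i$ and $j$, so it contributes at most $\delta_{i+1}\cdots\delta_j\,\eta^r$. Sum over $r\ge\max(1,j-i-1)$. ∎
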